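\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Seed}{\mathsf{Seed}}
\newcommand{\Refit}{\mathsf{Refit}}
\newcommand{\Graft}{\mathsf{Graft}}

\title{Grafting, Entropy, and Approximate Optimization\\
of Non-negative and Sparse Polynomials over the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a homogeneous polynomial $f$ of degree $d$ in $n$ variables, we look for a
unit vector that approximately maximizes $|f|$. Bhattiprolu, Ghosh, Guruswami,
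Lee and Tulsiani showed that time $n^{O(q)}$ suffices for approximation ratio
$O_d((n/q)^{d/2-1})$ in general, $O_d((n/q)^{d/4-1/2})$ when the coefficients
are non-negative, and $O_d(\sqrt{m/q})$ when there are $m$ monomials. We improve
the second and third of these bounds.

For non-negative coefficients we obtain ratio $n^{O(d^2/\log q)}$. For every
fixed degree and every $\varepsilon>0$, this gives an
$n^{\varepsilon}$-approximation in polynomial time and a constant-factor
approximation in time $2^{n^{\varepsilon}}$. The algorithm is deterministic and
solves no convex program. It enumerates short sequences of three elementary
operations on probability distributions, and is analyzed by an entropy argument.
It works for non-negative tensors over arbitrary $\ell_p$ balls. Consequently,
hypercontractive norms of non-negative matrices can be approximated within
$O(n^\varepsilon)$ in polynomial time, and Densest $k$-Subhypergraph in
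$d$-uniform hypergraphs within $O_d(n^{d/4+\varepsilon})$.

For polynomials with $m$ monomials we obtain ratio
$O_d((m/q)^{1/2-1/(2d-2)})$, relative to the level-$q$ sum-of-squares bound.
\end{abstract}

\tableofcontents

\section{Introduction}

For a homogeneous polynomial $f$ of degree $d$ in $n$ real variables, let
\begin{equation}
\|f\|_2 := \sup_{\|x\|_2=1}|f(x)| .
\end{equation}
This paper is about estimating $\|f\|_2$ and finding a vector that witnesses the
estimate. In degree two, an eigenvalue computation does both. From degree three
onward the problem is NP-hard \cite{HL13}. It includes injective tensor norms
and the $2\to4$ norm of a matrix, and through these it is tied to small-set
expansion and to quantum entanglement \cite{BBH12}.

The benchmark trade-off between time and accuracy is the main theorem of
Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani \cite[Theorem 1.1]{BGGLT17}. In
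time $n^{O(q)}$ it achieves the following ratios.
\begin{center}
\begin{tabular}{ll}
Arbitrary $f$: & $O_d\big((n/q)^{d/2-1}\big)$\\
$f$ with non-negative coefficients: & $O_d\big((n/q)^{d/4-1/2}\big)$\\
$f$ with $m$ monomials: & $O_d\big(\sqrt{m/q}\big)$
\end{tabular}
\end{center}
To our knowledge, none of the three exponents has been lowered since; see
\cite{Gho26} for a recent account. In particular, for non-negative coefficients
the best known ratio was polynomial in $n$ even when time $2^{n^{0.99}}$ was
allowed. We show that a polynomial ratio with an arbitrarily small exponent is
achievable in polynomial time, and a constant ratio in subexponential time.

\subsection{Our Algorithmic Results}

For a homogeneous polynomial $h$ of even degree $q$, the sum-of-squares (SoS)
bound on its maximum is
\begin{equation}\label{eq:Lambda}
\Lambda(h):=\inf\{\lambda : \lambda\|x\|_2^q-h \text{ is a sum of squares}\}.
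\end{equation}
When $2d$ divides $q$, we have $\|f\|_2\le\Lambda(f^{q/d})^{d/q}$. Throughout,
$O_d(\cdot)$ hides factors depending only on $d$, and $O(\cdot)$ hides absolute
constants. Running times omit a polynomial in the bit length of the input.

\begin{theorem}\label{thm:main}
Let $f$ be an $n$-variate homogeneous polynomial of degree $d\ge3$, and let
$q\le n$ be a positive multiple of $2d$. A deterministic algorithm with running
time $n^{O(q)}$ finds a unit vector $x$ with the following guarantees.
\begin{enumerate}
\item If $f$ has non-negative coefficients, then
\[
\|f\|_2\ \le\ n^{O(d^2/\log q)}\cdot f(x).
\]
\item If $f$ has at most $m$ monomials, where $m\ge q$, then
\[
\|f\|_2\ \le\ \Lambda(f^{q/d})^{d/q}\ \le\
O_d\Big((m/q)^{\frac12-\frac1{2d-2}}\Big)\cdot|f(x)| .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $d$ and non-negative coefficients, the ratios compare as follows, up
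to polylogarithmic factors in the middle column.
\begin{center}
\begin{tabular}{lll}
Time & \cite{BGGLT17} & Theorem~\ref{thm:main}\\ \hline
polynomial & $n^{d/4-1/2}$ & $n^{\varepsilon}$, for any fixed $\varepsilon>0$\\
quasi-polynomial & $n^{d/4-1/2}$ & $n^{O(d^2/\log\log n)}$\\
$2^{n^{\gamma}}$, fixed $0<\gamma<1$ & $n^{(1-\gamma)(d/4-1/2)}$ & $2^{O(d^2/\gamma)}$
\end{tabular}
\end{center}
Ratio $n^\varepsilon$ takes time $n^{2^{O(d^2/\varepsilon)}}$. Once $q$ exceeds
a threshold $2^{O(d)}$, the new ratio is at most $O_d(1)$ times the old one, and
it is polynomially smaller whenever $q\le n^{1-\Omega(1)}$. Below that threshold
the old bound may be better.
\end{remark}

\begin{remark}
In the sparse case, the polynomial-time ratio drops from $m^{1/2}$ to $m^{1/4}$
for cubics and to $m^{1/3}$ for quartics. We do not improve the bound for
arbitrary polynomials.
\end{remark}

The first part of Theorem~\ref{thm:main} is the main contribution. It comes from
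a result about non-negative tensors in which the Euclidean norm plays no special
role. For $T\in\R^{[n]^d}$, write
$T(x^1,\dots,x^d):=\sum_{I\in[n]^d}T_I\,x^1_{i_1}\cdots x^d_{i_d}$.

\begin{theorem}\label{thm:tensor}
Let $T\in\R_{\ge0}^{[n]^d}$ have at most $M$ non-zero entries, where
$2\le M\le n^d$. Let $p_1,\dots,p_d\in[1,\infty)$, and put
\[
A:=\sum_{j=1}^d\frac1{p_j},\qquad
\OPT:=\max\big\{T(x^1,\dots,x^d):\|x^j\|_{p_j}\le1\text{ for all }j\big\}.
\]
For every integer $q\ge4$, a deterministic algorithm with running time
$(dnq)^{O(q)}n^{O(d)}$ finds feasible non-negative vectors $x^1,\dots,x^d$ with
\[
\OPT\ \le\ 2\,M^{(A+2)/\lfloor\log_4q\rfloor}\cdot T(x^1,\dots,x^d).
\]
\end{theorem}

Choosing other exponents $p_j$ gives two further results.

\begin{corollary}\label{cor:matrix}
For $\varepsilon\in(0,1)$ and $1\le p<p'\le\infty$, the $p\to p'$ norm of a
non-negative $n\times n$ matrix can be approximated within $O(n^\varepsilon)$ in
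time $n^{2^{O(1/\varepsilon)}}$.
\end{corollary}

\begin{corollary}\label{cor:dksh}
Fix $d\ge2$ and $\varepsilon>0$. Given a $d$-uniform hypergraph on $n$ vertices
and an integer $k$, one can find in polynomial time a set of $k$ vertices that
contains the maximum possible number of hyperedges, up to a factor
$O_d(n^{d/4+\varepsilon})$.
\end{corollary}

\subsection{Connection to the sum-of-squares hierarchy}

The guarantees in \cite{BGGLT17} are all relative to SoS relaxations. Our sparse
bound has the same form, so it improves the known convergence rate of the
hierarchy for sparse polynomials.

Our bound for non-negative coefficients is relative to the true optimum. Since
the algorithm is deterministic, its output multiplied by the ratio is a
certified upper bound on $\|f\|_2$. We do not know whether SoS attains the same
ratio. A closely related hierarchy does not. There are quartics with
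non-negative coefficients for which the least spectral norm of a matrix
representing $f^{q/4}$, raised to the power $4/q$, exceeds $\|f\|_2$ by a factor
$n^{1/6}/(q\log n)^{O(1)}$ \cite[Theorem 1.7]{BGGLT17}. Theorem~\ref{thm:main}
shows that this gap is not an obstacle for polynomial-time algorithms in
general.

\subsection{Related Previous and Recent Works}

\noindent\textbf{Arbitrary Polynomials.}
He, Li and Zhang \cite{HLZ10} obtained ratio $O_d(n^{d/2-1})$ in polynomial
time, and So \cite{So11} improved this to $O_d((n/\log n)^{d/2-1})$. After
\cite{BGGLT17}, Hsieh, Kothari, Pesenti and Trevisan \cite{HKPT24} reached the
cubic ratio $O(\sqrt{n/q})$ in the shorter time $2^{O(q)}\mathrm{poly}(n)$.
Jeronimo, Wu and Xu \cite{JWX26} gave a simpler proof of the general trade-off.
Ghosh \cite{Gho26} proved large gaps for linear programming hierarchies on
random polynomials with signed coefficients.

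\medskip\noindent\textbf{Polynomials with Non-negative Coefficients.}
The closest earlier results are the bound of \cite{BGGLT17} quoted above and a
theorem of Barak, Kelner and Steurer \cite{BKS14}. The latter gives, in
quasi-polynomial time, an additive error of $\varepsilon$ times the spectral
norm of a matrix representing $f$. That norm can be polynomially larger than
$\|f\|_2$, so the theorem does not give a good multiplicative ratio in the worst
case. Their analysis, like ours, measures progress by entropy.

\medskip\noindent\textbf{Matrix Norms.}
The $p\to p'$ norm of a non-negative matrix is efficiently computable when
$p\ge p'$ \cite{Ste05,BV11}. Corollary~\ref{cor:matrix} concerns the remaining,
hypercontractive, range. For signed matrices with $n$ columns, Hopkins and
Tiegel \cite{HT26} approximate the $2\to4$ norm within $n^{1/8}$ in polynomial
time, and ask whether $n^\varepsilon$ is possible. Applying
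Theorem~\ref{thm:main} to $\|Ux\|_4^4$ shows that it is possible for
non-negative matrices $U$. The signed case remains open.

\medskip\noindent\textbf{Dense Subhypergraphs.}
For Densest $k$-Subhypergraph, the best exponent we know for general $d$ is
Taylor's $\frac d2-\frac12-\frac1{2d}$ \cite{Tay16}.
Corollary~\ref{cor:dksh} improves on it for all $d\ge4$. Smaller exponents than
ours are known for $d=2$ \cite{BCCFV10} and for $d=3$ \cite{CDKKR16,BGK17}.

\medskip\noindent\textbf{Origins of the Techniques.}
Our algorithm is in the spirit of the caterpillar procedure of Bhaskara et al.\
\cite{BCCFV10}, which guesses a few vertices and then expands and intersects
neighborhoods. The operation we call grafting is a step of iterative
proportional fitting \cite{Csi75}. The entropy formulation in
Lemma~\ref{lem:entropy} is standard for hypercontractive and Brascamp--Lieb
inequalities \cite{AG76,CC09}, and the coupling in Lemma~\ref{lem:graft} is the
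copy construction of Zhang and Yeung \cite{ZY98}. Our scores are Lagrangians of
information-bottleneck type \cite{WW75,TPB99}, and varying the multiplier is
analogous to computing the principal partition of a polymatroid \cite{Fuj80}.
Working through a sequence of separated scales is familiar from strong
regularity lemmas \cite{AFKS00}. The sparse bound combines a standard split into
high- and low-degree variables with the general bound of \cite{BGGLT17}.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} explains
the ideas. Section~\ref{sec:nonneg} proves Theorem~\ref{thm:tensor}, the first
part of Theorem~\ref{thm:main} and both corollaries. Section~\ref{sec:sparse}
proves the second part of Theorem~\ref{thm:main}. Section~\ref{sec:open} lists
open problems, and Appendix~\ref{app:precision} deals with numerical precision.

\section{Preliminaries and Notation}\label{sec:prelim}

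\noindent\textbf{Polynomials.}
We write $f=\sum_\alpha f_\alpha x^\alpha$, and $e_i$ for the $i$-th standard
basis vector. There is a unique symmetric tensor $T$ with $f(x)=T(x,\dots,x)$.
It spreads $f_\alpha$ equally over the at most $d!$ tuples that correspond to
$x^\alpha$. For independent uniform signs $\xi_1,\dots,\xi_d$, expanding gives
the polarization identity
\begin{equation}\label{eq:polar}
\E\big[\xi_1\cdots\xi_d\;f(\xi_1x^1+\dots+\xi_dx^d)\big]=d!\;T(x^1,\dots,x^d).
\end{equation}

\noindent\textbf{Distributions.}
Logarithms are natural unless a base is shown. If $\nu$ is a distribution on
$[n]^d$, then $\nu_j$ is its $j$-th marginal. $H$ denotes Shannon entropy, and
all random variables have finite range. We use the chain rule, the fact that
conditioning does not increase entropy, and Gibbs' inequality: if $\rho^w$ is a
distribution on the range of $Y$ for each value $w$ of $W$, then
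\begin{equation}\label{eq:gibbs}
0\ \le\ H(Y\mid W)\ \le\ \E\log\frac1{\rho^W(Y)} .
\end{equation}

\noindent\textbf{Sums of Squares.}
We write $g\preceq h$ if $h-g$ is a sum of squares. Definition \eqref{eq:Lambda}
is equivalent to the definition through matrix representations in
\cite{BGGLT17}. We need three standard facts.
\begin{itemize}
\item[(i)] $(\sum_iu_iv_i)^2\preceq(\sum_iu_i^2)(\sum_iv_i^2)$, by Lagrange's
identity.
\item[(ii)] If $0\preceq g\preceq h$, then $g^k\preceq h^k$, since
$h^k-g^k=(h-g)\sum_ih^ig^{k-1-i}$.
\item[(iii)] For even $k$, $(g+h)^k\preceq2^{k-1}(g^k+h^k)$, since every
non-negative binary form is a sum of squares.
\end{itemize}
The following result is used only in Section~\ref{sec:sparse}.

\begin{theorem}[{\cite[Theorem 1.1]{BGGLT17}}]\label{thm:old}
Let $g$ be an $N$-variate homogeneous polynomial of degree $d$, and let
$q\le N$ be a positive multiple of $2d$. In deterministic time $N^{O(q)}$ one
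can find a unit vector $y$ with
$\Lambda(g^{q/d})^{d/q}\le O_d((N/q)^{d/2-1})\cdot|g(y)|$.
\end{theorem}

\section{Overview of Proofs and Techniques}\label{sec:overview}

This section is informal, and the proofs do not rely on it. Think of $T$ as the
adjacency tensor of a $3$-uniform hypergraph, with all $p_j=2$.

\subsection{Warmup: What the Algorithm Enumerates}

The algorithm builds distributions $\nu$ on triples. Each one yields three unit
vectors $\sqrt{\nu_1},\sqrt{\nu_2},\sqrt{\nu_3}$, and the algorithm keeps the
best value $K$ that it sees. It starts from the uniform distribution on
hyperedges and has three operations. It may \emph{seed}, by taking a point mass
at a vertex. It may \emph{graft}, by replacing one marginal of a distribution
with the corresponding marginal of another. It may \emph{refit}, by weighting
each hyperedge with the product of the three unit vectors.

For example, grafting a seed $v$ onto the starting distribution gives the
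hyperedges at $v$. Grafting the second marginal of the result onto the starting
distribution gives hyperedges that touch the neighborhood of $v$. Grafting
another seed $u$ onto those, in a different position, keeps the ones that also
contain $u$. A sequence of operations is called a \emph{program}, and the
algorithm tries all programs of length at most $q$.

\subsection{An Identity for Entropies}

Draw a hyperedge $X=(X_1,X_2,X_3)$ in proportion to its contribution to an
optimal solution. Then $\log\OPT\le H(X)-\frac12\sum_jH(X_j)$, and we want to
bound the right side by $\log K$.

Let $W$ be a random program that is correlated with $X$. We regard its output
as a prediction of $X$, with expected log-loss $c(W)$ for the whole hyperedge
and $c_j(W)$ for $X_j$. A program can predict well by giving away information
about $X$. We therefore fix a price $s\in[0,1]$ and use the score
\[
H(X\mid W)-s\,c(W).
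\]
At $s=0$ the best score is $H(X)$, attained by revealing nothing. At $s=1$ the
best score is $0$, attained by revealing $X$.

Suppose that there were no limit on length, and that we could follow an optimal
program $W_s$ as $s$ grows, always extending the current one. The optimal score
would fall at rate $c(W_s)$, and so
\[
H(X)=\int_0^1c(W_s)\,ds .
\]
The main observation is that \emph{the same programs are optimal for every
vertex}. If some extension improved the analogous score for $X_j$, we could
graft a copy of it onto $W_s$ and improve the score for $X$ by exactly the same
amount. Hence also
\[
H(X_j)=\int_0^1c_j(W_s)\,ds .
\]
Finally, an optimal program cannot be improved by refitting, which means that
$c(W_s)\le\log K+\frac12\sum_jc_j(W_s)$. Integrating over $s$ would give
$\OPT\le K$.

\subsection{Keeping the Programs Short}

Grafting makes programs longer, so a program that is optimal among those of a
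given length need not be stable under grafting. We handle this with a budget for
future extensions, which is halved at every step. The price moves in increments
of $1/r$. At each step, either the log-loss can be lowered by $(\log M)/r$
without hurting a suitable potential, or the price can be raised with small
error. Each kind of step occurs at most $r$ times, so an initial budget of $4^r$
suffices. This is the source of the exponent $1/\log q$.

\subsection{Sparse Polynomials}

Only $dm/D$ variables can occur in more than $D$ monomials each, and
Theorem~\ref{thm:old} handles the restriction of $f$ to these. By
Cauchy--Schwarz, the remaining monomials contribute at most $O_d(\sqrt D)$ times
the largest Euclidean norm of a fiber of the tensor. A vector attaining that
norm, up to a factor depending on $d$, is easy to find. Balancing the two losses
determines $D$.

\section{$n^{O(d^2/\log q)}$-Approximation for Non-negative Coefficient
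Polynomials}\label{sec:nonneg}

Fix $T$, $M$, $p_1,\dots,p_d$ and $q$ as in Theorem~\ref{thm:tensor}, with
$T\ne0$. Put $a_j:=1/p_j$, so that $A=\sum_ja_j$. For distributions
$\pi_1,\dots,\pi_d$ on $[n]$, define
\[
Z(\pi_1,\dots,\pi_d):=\sum_{I\in[n]^d}T_I\prod_{j=1}^d\pi_j(i_j)^{a_j}.
\]
The entrywise power $\pi_j^{a_j}$ is a unit vector in $\ell_{p_j}$. Since
$T\ge0$, the optimum is attained at non-negative unit vectors, and so
$\OPT=\max Z$. For a distribution $\nu$ on $[n]^d$, write
$Z(\nu):=Z(\nu_1,\dots,\nu_d)$. We use exact arithmetic in this section.

\subsection{The Algorithm}

\begin{definition}[Programs]
A \emph{program} is a finite list of instructions, called lines. Each line
defines a distribution on $[n]^d$. The first line defines the uniform
distribution on the support of $T$. Every later line has one of the following
forms, where $\nu$ and $\nu'$ are specified by the numbers of earlier lines.
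\begin{itemize}
\item $\Seed(v)$, for $v\in[n]$, is the point mass at $(v,\dots,v)$.
\item $\Refit(\nu)$ gives probability $T_I\prod_j\nu_j(i_j)^{a_j}/Z(\nu)$ to the
tuple $I$. If $Z(\nu)=0$, it equals $\nu$.
\item $\Graft_j(\nu,\nu')$, for $j\in[d]$, draws $v$ from $\nu'_j$ and then
draws $I$ from $\nu$ conditioned on $i_j=v$. If $\nu_j(v)=0$, it takes
$I=(v,\dots,v)$.
\end{itemize}
The \emph{output} $\nu^w$ of a program $w$ is the distribution on its last line.
\end{definition}

The algorithm evaluates all programs with at most $q$ lines. It picks a program
$w$ attaining
\[
K:=\max\{Z(\nu^w): w\text{ has at most }q\text{ lines}\},
\]
and returns the vectors $x^j=(\nu^w_j)^{a_j}$. The one-line program shows that
$K>0$. There are at most $n+q+dq^2$ choices for each line, and a line can be
evaluated in time $n^{O(d)}$. The total time is therefore
$(dnq)^{O(q)}n^{O(d)}$.

\subsection{Upper Bounding the Optimum by Entropies}

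Let $\pi^*_1,\dots,\pi^*_d$ maximize $Z$. From now on, $X=(X_1,\dots,X_d)$ is a
random tuple with law
\[
\mu(I):=\frac{T_I\prod_j\pi_j^*(i_j)^{a_j}}{\OPT}.
\]
In particular, $X$ lies in the support of $T$. Set
$\kappa:=\log K-\E\log T_X$.

\begin{lemma}\label{lem:entropy}
$\displaystyle\log\frac{\OPT}{K}\ \le\ H(X)-\sum_ja_jH(X_j)-\kappa$.
\end{lemma}

\begin{proof}
Take logarithms in the definition of $\mu(X)$, and then expectations. This gives
\[
\log\OPT=H(X)+\E\log T_X+\sum_ja_j\,\E\log\pi^*_j(X_j).
\]
By \eqref{eq:gibbs}, $\E\log\pi_j^*(X_j)\le-H(X_j)$. Now subtract $\log K$.
\end{proof}

\subsection{Random Programs}

A \emph{random program} $W$ is a random variable, jointly distributed with $X$,
whose values are programs of one fixed length $|W|$. Only the joint law of
$(X,W)$ matters. Random programs are used only in the analysis, and their laws
may depend on $\mu$ in any way.

A random program $W'$ \emph{extends $W$ by at most $b$ lines} if
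$|W|\le|W'|\le|W|+b$ and the pair consisting of $X$ and the first $|W|$ lines of
$W'$ has the same law as $(X,W)$. In that case we identify $W$ with this prefix
of $W'$. Extension is transitive, and $W$ extends itself.

\begin{definition}[Costs and scores]
The \emph{costs} of $W$ are
\[
c(W):=\E\log\frac1{\nu^W(X)},\qquad c_j(W):=\E\log\frac1{\nu^W_j(X_j)} .
\]
When the relevant cost is finite, the \emph{scores} of $W$ at price $s\ge0$ are
\[
\phi(W,s):=H(X\mid W)-s\,c(W),\qquad \phi_j(W,s):=H(X_j\mid W)-s\,c_j(W).
\]
\end{definition}

Note that $0\le c_j(W)\le c(W)$, and that $H(X\mid W)\le c(W)$ by
\eqref{eq:gibbs}. The next two lemmas describe the effect of refitting and
grafting.

\begin{lemma}[Refitting]\label{lem:refit}
Suppose that $|W|\le q$ and $c(W)<\infty$. Then $W$ has an extension $W''$ by one
line with
\[
H(X\mid W'')=H(X\mid W),\qquad c(W'')\le\kappa+\sum_ja_jc_j(W).
\]
\end{lemma}

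\begin{proof}
Append the instruction that refits the last line. The instruction is the same
for all values of $W$, so $W$ and $W''$ determine each other. This gives the
first claim. Almost surely $T_X>0$ and $\nu^W(X)>0$, so $Z(\nu^W)>0$. Also
$Z(\nu^W)\le K$, because $|W|\le q$. Hence
\[
\nu^{W''}(X)\ \ge\ \frac{T_X}{K}\prod_j\nu^W_j(X_j)^{a_j}.
\]
Taking logarithms and expectations gives the second claim.
\end{proof}

\begin{lemma}[Grafting]\label{lem:graft}
Let $W'$ extend $W$, and let $j\in[d]$. Suppose that $c(W)$ and $c_j(W')$ are
finite. Then $W$ has an extension $W''$ with $|W''|=|W'|+1$ such that
\begin{align}
H(X\mid W'')-H(X\mid W)&=H(X_j\mid W')-H(X_j\mid W),\label{eq:graftH}\\
c(W'')-c(W)&=c_j(W')-c_j(W).\label{eq:graftc}
\end{align}
In particular, $\phi(W'',s)-\phi(W,s)=\phi_j(W',s)-\phi_j(W,s)$ for every $s$.
\end{lemma}

\begin{proof}
Draw $(X,W)$. Then draw $\widetilde W$ from the conditional law of $W'$ given
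$(X_j,W)$, without looking at the other coordinates of $X$. This construction
has three properties:
\begin{itemize}
\item $W$ is a prefix of $\widetilde W$;
\item $(X_j,\widetilde W)$ has the same law as $(X_j,W')$;
\item $X$ and $\widetilde W$ are conditionally independent given $(X_j,W)$.
\end{itemize}
Let $W''$ be $\widetilde W$ followed by the instruction
$\Graft_j(\nu^W,\nu^{\widetilde W})$. This instruction refers to the fixed line
numbers $|W|$ and $|W'|$, so $W''$ and $\widetilde W$ determine each other. By
the chain rule and the three properties,
\begin{align*}
H(X\mid W'')&=H(X_j\mid\widetilde W)+H(X\mid X_j,\widetilde W)\\
&=H(X_j\mid W')+H(X\mid X_j,W)\\
&=H(X_j\mid W')+H(X\mid W)-H(X_j\mid W),
\end{align*}
which is \eqref{eq:graftH}. Since $c(W)$ is finite, $\nu_j^W(X_j)>0$ almost
surely. Therefore
\[
\nu^{W''}(X)=\nu^{\widetilde W}_j(X_j)\cdot\frac{\nu^W(X)}{\nu^W_j(X_j)} .
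\]
Taking logarithms and expectations, and using the second property, gives
\eqref{eq:graftc}.
\end{proof}

\subsection{A Potential Function}

Put
\[
r:=\lfloor\log_4q\rfloor,\qquad\delta:=1/r,\qquad R:=\delta\log M .
\]
Suppose that $c(W)<\infty$. For an integer $t\ge0$, let $S_j(W,s,t)$ be the
supremum of $\phi_j(W',s)$ over all $W'$ that extend $W$ by at most $2^t-1$
lines and have $c_j(W')<\infty$. It is finite, because it lies between
$\phi_j(W,s)$ and $\log n$. The potential is
\[
\Phi(W,s,t):=\phi(W,s+\delta)-\sum_{j=1}^da_j\,S_j(W,s,t).
\]
The first term is deliberately evaluated at the next price, $s+\delta$.

\begin{lemma}\label{lem:S}
Let $c(W)<\infty$ and $t\ge1$. Then the following hold for every $j$.
\begin{enumerate}
\item $S_j(W,0,t)\le H(X_j)$.
\item $S_j(W,1,t)\ge0$.
\item If $W''$ extends $W$ by at most $2^{t-1}$ lines and $c(W'')<\infty$, then
$S_j(W'',s,t-1)\le S_j(W,s,t)$ for every $s$.
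\end{enumerate}
\end{lemma}

\begin{proof}
The first item holds because $\phi_j(W',0)=H(X_j\mid W')\le H(X_j)$. For the
second, let $W'$ be $W$ followed by $\Seed(X_j)$. Then $H(X_j\mid W')=0$ and
$c_j(W')=0$. For the third, an extension of $W''$ by at most $2^{t-1}-1$ lines
extends $W$ by at most $2^t-1$ lines.
\end{proof}

The next lemma is the heart of the analysis. At the expense of halving the
budget, we can either lower the cost or raise the price.

\begin{lemma}\label{lem:step}
Let $|W|\le q$, $c(W)<\infty$, $t\ge1$ and $0\le s\le1-\delta$. At least one of
the following holds.
\begin{itemize}
\item[(a)] There is an extension $W''$ of $W$ by at most $2^{t-1}$ lines with
\[
c(W'')<c(W)-R\qquad\text{and}\qquad\Phi(W'',s,t-1)\ge\Phi(W,s,t).
\]
\item[(b)] $\Phi(W,s+\delta,t-1)\ \ge\ \Phi(W,s,t)-\delta\big(\kappa+(A+1)R\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
By the third item of Lemma~\ref{lem:S}, to establish (a) it suffices to find an
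extension $W''$ by at most $2^{t-1}$ lines with
\begin{equation}\label{eq:suffices}
c(W'')<c(W)-R\qquad\text{and}\qquad\phi(W'',s+\delta)\ge\phi(W,s+\delta).
\end{equation}

\smallskip\noindent
\textbf{Case 1:} $c(W)>\kappa+\sum_ja_jc_j(W)+R$.

The extension from Lemma~\ref{lem:refit} has one extra line. It lowers the cost
by more than $R$ and leaves the conditional entropy unchanged. So it satisfies
\eqref{eq:suffices}.

\smallskip\noindent
\textbf{Case 2:} $S_j(W,s+\delta,t-1)>S_j(W,s,t)-\delta c_j(W)+\delta R$ for
some $j$.

By the definition of $S_j$, there is an extension $W'$ of $W$ by at most
$2^{t-1}-1$ lines with $c_j(W')<\infty$ and
\begin{equation}\label{eq:witness}
\phi_j(W',s+\delta)\ >\ S_j(W,s,t)-\delta c_j(W)+\delta R .
\end{equation}
Both $W'$ and $W$ take part in the supremum that defines $S_j(W,s,t)$.
Substituting $S_j(W,s,t)\ge\phi_j(W',s)$ into \eqref{eq:witness} gives
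\[
c_j(W')<c_j(W)-R .
\]
Substituting $S_j(W,s,t)\ge\phi_j(W,s)$ into \eqref{eq:witness} gives
\[
\phi_j(W',s+\delta)>\phi_j(W,s+\delta)+\delta R .
\]
Lemma~\ref{lem:graft} now provides an extension $W''$ of $W$ by at most
$2^{t-1}$ lines that transfers both gains from $X_j$ to $X$. That is,
$c(W'')<c(W)-R$ and $\phi(W'',s+\delta)>\phi(W,s+\delta)+\delta R$. So
\eqref{eq:suffices} holds.

\smallskip\noindent
\textbf{Case 3:} neither of the previous cases applies.

Using first the failure of Case 2 and then the failure of Case 1,
\begin{align*}
\Phi(W,s+\delta,t-1)-\Phi(W,s,t)
&=-\delta c(W)+\sum_ja_j\big(S_j(W,s,t)-S_j(W,s+\delta,t-1)\big)\\
&\ge-\delta\Big(c(W)-\sum_ja_jc_j(W)\Big)-\delta AR\\
&\ge-\delta\big(\kappa+R+AR\big).
\end{align*}
This is (b).
\end{proof}

\subsection{Approximation for Non-negative Tensors}

\begin{theorem}\label{thm:K}
$\OPT\le M^{(A+2)/r}\cdot K$.
\end{theorem}

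\begin{proof}
Let $W_0$ be the one-line program. Since $X$ lies in the support of $T$, we have
$c(W_0)\le\log M=rR$. Start from the state $(W,s,t)=(W_0,0,2r)$, and apply
Lemma~\ref{lem:step} as long as $s<1$. If (a) holds, move to $(W'',s,t-1)$.
Otherwise move to $(W,s+\delta,t-1)$.

We check that the lemma keeps applying. The cost is non-negative, starts at no
more than $rR$, and falls by more than $R$ in each step of type (a). So there
are at most $r-1$ such steps. There are at most $r$ steps of type (b). Thus
$t\ge1$ in every state, including the last. The length of $W$ never exceeds
$1+\sum_{t=1}^{2r}2^{t-1}=4^r\le q$.

The process therefore stops in a state $(W,1,t)$ with $t\ge1$, after exactly
$r=1/\delta$ steps of type (b). Summing the changes in potential gives
\[
\Phi(W,1,t)\ \ge\ \Phi(W_0,0,2r)-\kappa-(A+1)R .
\]
At the start, the first item of Lemma~\ref{lem:S} gives
\[
\Phi(W_0,0,2r)\ \ge\ H(X)-\delta c(W_0)-\sum_ja_jH(X_j)
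\ \ge\ H(X)-\sum_ja_jH(X_j)-R .
\]
At the end, the second item of Lemma~\ref{lem:S} and \eqref{eq:gibbs} give
\[
\Phi(W,1,t)\ \le\ H(X\mid W)-(1+\delta)\,c(W)\ \le\ 0 .
\]
Combining the last three displays, $H(X)-\sum_ja_jH(X_j)-\kappa\le(A+2)R$. By
Lemma~\ref{lem:entropy}, $\log(\OPT/K)\le(A+2)R=\frac{A+2}{r}\log M$.
\end{proof}

The vectors returned by the algorithm have value $K$, so this proves
Theorem~\ref{thm:tensor}. The factor $2$ in that theorem pays for finite
precision; see Appendix~\ref{app:precision}.

\subsection{Approximation for Polynomials, Matrices and Hypergraphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Let $T\ge0$ be the symmetric tensor of $f$. Apply Theorem~\ref{thm:tensor} with
all $p_j=2$ and $M=n^d$, so that $A=d/2$. Since $2d\le q\le n$, this takes time
$n^{O(q)}$. We have $\|f\|_2\le\OPT$, because $|f(x)|\le f(|x|)$.

Let $x^1,\dots,x^d$ be the vectors returned, and let $y=x^1+\dots+x^d$. Then
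$\|y\|_2\le d$. Every term in the expansion of $T(y,\dots,y)$ is non-negative,
and $d!$ of the terms equal $T(x^1,\dots,x^d)$. So $x=y/\|y\|_2$ satisfies
$f(x)\ge(d!/d^d)\,T(x^1,\dots,x^d)$. Since $d!/d^d\ge e^{-d}$,
\[
\|f\|_2\ \le\ 2e^d\cdot n^{\frac{d(d+4)}{2\lfloor\log_4q\rfloor}}\cdot f(x).
\]
The factor $2e^d$ is at most $n^{O(d/\log q)}$, because $q\le n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matrix}]
Let $p''\in[1,\infty)$ be the exponent conjugate to $p'$. Then
$\|U\|_{p\to p'}=\max\{y^{\mathsf T}Ux:\|y\|_{p''}\le1,\ \|x\|_p\le1\}$. Apply
Theorem~\ref{thm:tensor} with $d=2$, $A\le2$, $M=n^2$ and
$q=4^{\lceil8/\varepsilon\rceil}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dksh}]
We may assume that $d\le k<n$. Write $k=n^\theta$ and $a=1-\theta$. Let $e^*$ be
the optimum. Let $T_I=1$ if $I$ is an ordering of a hyperedge, and $T_I=0$
otherwise. Take all $p_j=1/a$. The normalized indicator of an optimal set shows
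that $\OPT\ge d!\,e^*k^{-ad}$. Theorem~\ref{thm:tensor}, with a large enough
constant $q$, gives non-negative vectors $x^j$ with $\|x^j\|_{1/a}\le1$ and
\[
T(x^1,\dots,x^d)\ \ge\ \frac{d!\,e^*}{2n^\varepsilon k^{ad}} .
\]
These vectors have entries in $[0,1]$, and $\|x^j\|_1\le n^{1-a}=k$ by H\"older's
inequality.

For $j=1,\dots,d$ in turn, regard the value as a non-negative linear function of
$x^j$. It is at most the sum of the $k$ largest coefficients of this function.
Replace $x^j$ by the indicator of the set $V_j$ of the $\lfloor k/d\rfloor$
largest coefficients. This loses a factor of at most
$k/\lfloor k/d\rfloor\le2d$.

The union of the sets $V_j$ has at most $k$ vertices. Each hyperedge inside it
contributes at most $d!$ to the final value. So it contains at least
$e^*/(2(2d)^dn^\varepsilon k^{ad})$ hyperedges. Finally,
$k^{ad}=n^{d\theta(1-\theta)}\le n^{d/4}$.
\end{proof}

\section{$(m/q)^{1/2-1/(2d-2)}$-Approximation for $m$-sparse
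Polynomials}\label{sec:sparse}

Let $f\ne0$ have degree $d\ge3$ and at most $m$ monomials, where $m\ge q$. Put
\[
D:=(m/q)^{\frac{d-2}{d-1}} .
\]
Call a variable \emph{heavy} if it occurs in more than $D$ monomials of $f$, and
\emph{light} otherwise. There are at most $dm/D$ heavy variables. Write
$f=g+h$, where $g$ consists of the monomials in which all variables are heavy.
Let
\[
B:=\max_{|\beta|=d-1}\Big(\sum_{i=1}^nf_{\beta+e_i}^2\Big)^{1/2}.
\]

\subsection{Monomials with a Light Variable}

\begin{lemma}\label{lem:light}
We have $h^2\preceq DB^2\|x\|_2^{2d}$. Moreover, a unit vector $z$ with
$|f(z)|\ge B/d^d$ can be found in time $n^{O(d)}$.
\end{lemma}

\begin{proof}
For each monomial $x^\alpha$ of $h$, choose a light variable $x_{i(\alpha)}$
that divides it, and put $\beta(\alpha)=\alpha-e_{i(\alpha)}$. By fact (i) of
Section~\ref{sec:prelim},
\[
h^2\ \preceq\ \Big(\sum_\alpha x_{i(\alpha)}^2\Big)
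\Big(\sum_\alpha f_\alpha^2\,x^{2\beta(\alpha)}\Big).
\]
Each variable is chosen at most $D$ times, so the first factor is
coefficient-wise at most $D\|x\|_2^2$. In the second factor, the coefficient of
$x^{2\beta}$ is at most $\sum_if_{\beta+e_i}^2\le B^2$. So that factor is
coefficient-wise at most $B^2\|x\|_2^{2d-2}$. All monomials involved are
squares, and the first claim follows.

For the second claim, let $T$ be the symmetric tensor of $f$. Let $\beta$ attain
the maximum in the definition of $B$, and write
$x^\beta=x_{i_2}\cdots x_{i_d}$. The vector $u$ with entries
$u_i=T_{(i,i_2,\dots,i_d)}$ has $\|u\|_2\ge B/d!$, and
\[
T\big(u/\|u\|_2,e_{i_2},\dots,e_{i_d}\big)=\|u\|_2 .
\]
By \eqref{eq:polar}, one of the $2^d$ signed sums $z'$ of these $d$ unit vectors
satisfies $|f(z')|\ge d!\,\|u\|_2\ge B$. Since $\|z'\|_2\le d$, we can take
$z=z'/\|z'\|_2$.
\end{proof}

\subsection{Monomials with Only Heavy Variables}

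\begin{lemma}\label{lem:heavy}
In time $n^{O(q)}$ one can find a unit vector $y$ such that
$g^{q/d}\preceq\lambda^{q/d}\|x\|_2^q$ for some
$0\le\lambda\le O_d(\sqrt D)\cdot|f(y)|$.
\end{lemma}

\begin{proof}
If $g=0$, take $\lambda=0$. Otherwise, regard $g$ as a polynomial in a list $x'$
of $N$ variables. The list consists of the heavy variables, padded with light
ones if necessary to make $N\ge q$. Then
\[
N/q\ \le\ \max\{1,\ dm/(Dq)\}\ \le\ d\,(m/q)^{1/(d-1)},
\]
and so $(N/q)^{d/2-1}=O_d(\sqrt D)$. Theorem~\ref{thm:old} gives a unit vector
$y$ with $\Lambda(g^{q/d})^{d/q}\le O_d(\sqrt D)\,|g(y)|$. Setting the light
coordinates of $y$ to zero and renormalizing cannot decrease $|g(y)|$. After
this change, $f(y)=g(y)$.

Take $\lambda=2\Lambda(g^{q/d})^{d/q}$, which is positive. Then
$g^{q/d}\preceq\lambda^{q/d}\|x'\|_2^q\preceq\lambda^{q/d}\|x\|_2^q$.
\end{proof}

\subsection{Combining the Two Parts}

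\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Let $k=q/d$, which is even. By Lemma~\ref{lem:light} and fact (ii),
$h^k\preceq(\sqrt DB)^k\|x\|_2^q$. By fact (iii) and Lemma~\ref{lem:heavy},
\[
f^k\ \preceq\ 2^{k-1}(g^k+h^k)\ \preceq\
2^{k-1}\big(\lambda^k+(\sqrt DB)^k\big)\|x\|_2^q .
\]
Therefore
\[
\Lambda(f^k)^{1/k}\ \le\ 2\max\{\lambda,\sqrt DB\}\ \le\
O_d(\sqrt D)\cdot\max\{|f(y)|,|f(z)|\}.
\]
The algorithm returns the better of $y$ and $z$. Since
$\sqrt D=(m/q)^{\frac12-\frac1{2d-2}}$, the proof is complete.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item Can the exponent $1/\log q$ in Theorem~\ref{thm:tensor} be replaced by
$1/q^{\Omega(1)}$? That would give a constant-factor approximation in
quasi-polynomial time. The logarithm comes from halving the budget in
Lemma~\ref{lem:step}.
\item Does a constant level of SoS, with non-negativity constraints, achieve
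ratio $n^\varepsilon$ for non-negative coefficients? We do not know a substitute
for the coupling of Lemma~\ref{lem:graft} that works for pseudo-distributions.
\item Can the exponent $d/2-1$ for arbitrary polynomials be lowered? Our entropy
argument needs non-negativity from its first step.
\item Can the exponent $d/4$ in Corollary~\ref{cor:dksh} be lowered to
$(d-1)/4$? This would extend the bound of \cite{BCCFV10} from graphs to all
uniformities.
\end{enumerate}

\appendix

\section{Numerical Precision}\label{app:precision}

We show that the algorithm of Section~\ref{sec:nonneg} can store short rational
numbers. Let $\eta:=\min\{\delta R,\ 1/(10(A+1))\}$ and
$L:=\lceil2n^d/\eta\rceil$. Since $M\ge2$, we have $1/\eta=O(r^2+d)$.

The first line and all seeds are stored exactly. For any other line, let $\nu$
be the exact result of applying the instruction to the stored earlier lines. By
a fixed deterministic procedure, compute integers
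$N_I\in[L\nu(I),L\nu(I)+2]$, and store $\hat\nu(I):=N_I/\sum_JN_J$. This takes
polynomial time, since the formulas involve only sums, products, quotients and
powers of non-negative numbers. The stored entries have $O(\log L)$ bits, and
\[
\hat\nu(I)\ \ge\ \frac{L}{L+2n^d}\,\nu(I)\ \ge\ e^{-\eta}\,\nu(I).
\]

Define outputs, costs and $K$ using the stored distributions.
Lemmas~\ref{lem:entropy} and~\ref{lem:S} are unaffected, as are the entropy
identities in Lemmas~\ref{lem:refit} and~\ref{lem:graft}. In those two lemmas,
the upper bound on $c(W'')$ increases by at most $\eta$.

In the proof of Lemma~\ref{lem:step}, replace $R$ by $R+\eta$ in the conditions
that define Cases 1 and 2. In both cases we still get $c(W'')<c(W)-R$. In Case 1
the score still increases. In Case 2 it increases by at least
$\delta(R+\eta)-(s+\delta)\eta$, which is non-negative because $s+\delta\le1$
and $\eta\le\delta R$. So alternative (a) is unchanged, while the loss in
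alternative (b) grows by $\delta(A+1)\eta$. The bound of Theorem~\ref{thm:K} is
therefore multiplied by at most $e^{(A+1)\eta}\le e^{1/10}$.

Finally, we compare the values $Z(\nu^w)$ up to a factor $1.1$, and round the
entries of the output vectors down with relative error at most $1/(10d)$. The
three losses together are less than a factor $2$.

\end{document}
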